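# Ihara-type identities in every type and for every representation of the dual group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fang, Li and Wang expressed the spin L-function of a finite quotient of the building of PGSp₄ through zeta functions of closed geodesics. We prove an identity of this kind for every irreducible Bruhat–Tits building and, for split groups, for every representation of the dual group. For the standard L-functions of the classical groups of any rank, we determine all factors and exponents.

## 1. Introduction

### 1.1 Previous results

Ihara's theorem [Ih] identifies the zeta function of a finite quotient of the tree of PGL₂ with an unramified L-function, up to a power of $1-u^2$. The known analogues in higher rank are the following.

- PGL₃, standard L-function: Kang–Li [KL] and Kang–Li–Wang [KLW1]. Kang–Wang [KW] extended this to combinatorial $\tilde A_2$-complexes.
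- PGSp₄, spin L-function: Fang–Li–Wang [FLW].
- PGSp₄, degree five L-function: Kang–Li–Wang [KLW2].
- PGLₙ over a local field or division algebra, standard L-function: Kang–Yu [KY] (2026). For type-preserving $\Gamma$ they prove
$$(1-u^n)^{\chi}L(\Gamma,q^{(n-1)/2}u)=\prod_{k=1}^{n-1}Z_k^\epsilon(u)^{(-1)^{k+1}},$$
where $Z_k^\epsilon$ counts closed $k$-dimensional strips with signs.

For general groups, geodesic zeta functions are known to be rational [DK]. To my knowledge, no identity with a Langlands L-function was known for $G_2$, for any group of rank at least 3 outside type A, or for general representations of the dual group of PGLₙ. We treat all these cases.

### 1.2 Setting

Let $\Phi$ be an irreducible reduced root system of linear forms on a Euclidean space $E$. It has Weyl group $W$, simple reflections $S$, simple roots $\alpha_s$ and coroot lattice $Q$. Let $\Lambda$ be the coweight lattice; in type $C_r$ we also allow $\Lambda=Q=\mathbb Z^r$. Write
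$$\tilde W=\Lambda\rtimes W=W_a\rtimes\Omega,$$
where $(W_a,S_a)$ is the affine Weyl group and $\Omega$ stabilizes the fundamental alcove $C$.

Let $X$ be a building of type $W_a$, not necessarily thick, in which each panel of type $s$ lies in $q_s+1$ chambers. Assume $q_s=v^{2n_s}$, with $v>1$ and $\Omega$-invariant integers $n_s\ge0$. Let $\Gamma$ act freely and cocompactly on $X$, permuting types through $\Omega$. This covers all torsion-free cocompact lattices in simple groups over non-archimedean local fields.

The set $\mathcal C=\{\text{chambers}\}\times\Omega$ of marked chambers has the $\Gamma$-invariant distance $\delta((c,\omega),(c',\omega'))=\omega^{-1}\delta(c,c')\omega'\in\tilde W$. The affine Hecke algebra $H$ of $\tilde W$ acts on the space $M$ of functions on $\Gamma\backslash\mathcal C$ by
$$T_wf(c)=\sum_{\delta(c,c')=w}f(c').$$
Put $\tilde T_w=q_w^{-1/2}T_w$. Let $\theta_\lambda$ be the Bernstein elements; for dominant $\lambda$, $\theta_\lambda$ is $\tilde T$ of the translation by $\lambda$. If $K$ is a set of simple reflections with $W_K$ finite, let $H(K)$ be its Hecke algebra and $e_K=\sum_{W_K}T_w/\sum_{W_K}q_w$. Put $e=e_S$ and $N=\dim eM$. Thus $N$ counts the vertices of $\Gamma\backslash X$ whose types occur in $\Lambda$.

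For a finite $W$-stable multiset $\Xi\subset\Lambda$, put $p_n=\sum_{\lambda\in\Xi}\theta_{n\lambda}$ and
$$L(\Xi,u)=\exp\sum_{n\ge1}\operatorname{tr}(ep_n\mid M)\frac{u^n}{n}=\prod_t\prod_{\lambda\in\Xi}(1-t(\lambda)u)^{-1}.$$
Here $t\in\operatorname{Hom}(\Lambda,\mathbb C^\times)/W$ runs over the $N$ Satake parameters of $eM$. If $G$ is split adjoint and $\Xi$ is the multiset of weights of a representation $\varrho$ of $\hat G$, this is the product of the Langlands factors $L(\pi,\varrho,u)$ over the unramified $\pi\subset L^2(\Gamma\backslash G)$.

### 1.3 Geodesic zeta functions

A *geodesic type* is a pair $(K,x)$, with $K\subsetneq S_a$ and $x\in\tilde W$, such that $xKx^{-1}=K$, $x$ is shortest in $xW_K$, and $\ell(x^n)=n\ell(x)>0$ for all $n\geq 1$.

A $K$-residue $\mathfrak r\subset\mathcal C$ is a class for the relation $\delta\in W_K$, that is, a marked facet. Draw an arrow $\mathfrak r\to\mathfrak r'$ if $\delta(c,c')=x$ for some $c\in\mathfrak r$ and $c'\in\mathfrak r'$. The relation $\delta(c,c')=x$ is then a bijection between $\mathfrak r$ and $\mathfrak r'$. Any path lifts to chambers with $\delta(c_i,c_j)=x^{j-i}$, so it advances along a straight line in one apartment. Modulo $\Gamma$ we obtain a finite directed multigraph. Its cycles are the *closed geodesics* of type $(K,x)$.

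A *coefficient* for $(K,x)$ is a finite-dimensional right $H(K)$-module $V$ with a linear automorphism $\sigma$ of finite order such that $\sigma(aT_s)=\sigma(a)T_{xsx^{-1}}$. Attach the fibre $V\otimes_{H(K)}\mathbb C^{\mathfrak r}$ to $\mathfrak r$, and the map $\sigma\otimes(\text{pullback})$ to each arrow. Each closed geodesic $\mathfrak c$ then has a holonomy of finite order. Define
$$Z(K,x,V;u)=\prod_{\mathfrak c\text{ primitive}}\det(1-u^{|\mathfrak c|}\operatorname{hol}_{\mathfrak c})^{-1}=\det\big(1-u\,\sigma\otimes T_x\mid V\otimes_{H(K)}M\big)^{-1}.\tag{1}$$
The second equality is the usual cycle expansion of the determinant of a block adjacency matrix. For the *trivial* coefficient ($V=\mathbb C$, $T_s\mapsto q_s$, $\sigma=1$), this is the counting zeta function $\prod_{\mathfrak c}(1-u^{|\mathfrak c|})^{-1}$.

### 1.4 New results

A *monomial* is a root of unity times a rational power of $v$.

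**Theorem A.** *For every $\Xi$ there are finitely many geodesic types $(K_j,x_j)$, coefficients $V_j$, integers $k_j$ and $d_j\ge1$, monomials $\beta_i,\beta_j'$, and rational numbers $\kappa_i$, all independent of $X$ and $\Gamma$, such that*
$$L(\Xi,u)=\prod_i(1-\beta_iu)^{\kappa_iN}\ \prod_jZ\big(K_j,x_j,V_j;\beta'_ju^{d_j}\big)^{k_j},\qquad \kappa_iN\in\mathbb Z.$$
*The types, the integers $k_j,d_j$ and the monomials can be chosen uniformly in $v$, with $V_j$ varying continuously. If $\Phi$ has type A or rank at most two, all $V_j$ can be taken trivial.*

In general the proof gives no closed formula for $V_j$ and $k_j$. For the standard L-functions of classical groups we obtain one.

Take $\Phi=C_r$ with $r\ge2$, $\Lambda=\mathbb Z^r$ with basis $\epsilon_i$, and $\Xi=\{\pm\epsilon_i\}$. The walls $\xi_i\pm\xi_j\in\mathbb Z$ have parameter $q>1$. The walls $\xi_i\in\frac12+\mathbb Z$ have parameter $q_0$, and the walls $\xi_i\in\mathbb Z$ have parameter $q_r$. Buildings of types $\tilde B_r$ and $\tilde D_r$ take this form after subdivision by the missing walls, which receive parameter 1. Thus $(q_0,q_r)$ is $(1,q)$, $(q,q)$, $(1,1)$ for split $\mathrm{SO}_{2r+1}$, $\mathrm{Sp}_{2r}$, $\mathrm{SO}_{2r}$ respectively. In each case $L(\Xi,z)$ is the standard L-function, apart from a factor $(1-z)^{-N}$ for $\mathrm{Sp}_{2r}$.

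For $1\le k\le r$ and $\emptyset\ne D\subset\mathbb Z/k$, let $\Pi_{k,D}$ be the convex hull of the lines
$$\epsilon_1+\dots+\epsilon_i+\mathbb R(\epsilon_1+\dots+\epsilon_k),\qquad i\in D.$$
It is a strip of dimension $|D|$. Let $d=d(D)$ be the least positive period of $D$, and let $\varepsilon(D)$ be the sign of the permutation $i\mapsto i+d$ of $D$. Put
$$\omega_k(\xi)=(\xi_k+1,\xi_1,\dots,\xi_{k-1},\xi_{k+1},\dots,\xi_r).$$
Then $\omega_k^d$ preserves $\Pi_{k,D}$. It therefore acts on the $\Gamma$-classes of those maps $\Pi_{k,D}\to X$ that extend to type-preserving apartment charts. Let $Z_{k,D}(u)=\prod_{\mathfrak c}(1-u^{|\mathfrak c|})^{-1}$, where $\mathfrak c$ runs over the finite orbits, that is, the primitive closed strips.

**Theorem B.** *With $D$ running over nonempty subsets of $\mathbb Z/k$ up to translation,*
$$L\big(\Xi,\sqrt{q_0q_r}\,q^{r-1}u\big)\prod_{j=0}^{r-1}(1-q^ju)^{A_j}(1+q_0q^ju)^{B_j}=\prod_{k=1}^r\prod_DZ_{k,D}\big(\varepsilon(D)u^{d(D)}\big)^{(-1)^{|D|-1}}.$$
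*The integers $A_j,B_j$ are given by the partial fraction expansion*
$$N\sum_{k=1}^r\frac1{1-q^k}\prod_{j=r-k}^{r-1}\frac{(1-q^{j+1})(1-q_0q_rq^{r-1+j}u^2)}{(1-q^ju)(1+q_0q^ju)}=\text{const}+\sum_{j=0}^{r-1}\Big(\frac{A_j}{1-q^ju}+\frac{B_j}{1+q_0q^ju}\Big).\tag{2}$$

**Example: $\mathrm{PGSp}_4=\mathrm{SO}_5$.** Here (2) gives $A_0=B_0=\frac N2(1-q)(1-q^3)=\chi(\Gamma\backslash X)$ and $A_1=B_1=\frac N2(1-q^2)$. In the notation of [FLW], the right side is
$$\frac{\det(1+L_Iu)}{\det(1-L_{P_1}u)\det(1-L_{P_2}u^2)}.$$
Under their hypothesis $\operatorname{ord}\det\Gamma\subset4\mathbb Z$, the numerator is even in $u$ and $N=2N_p$. So we recover their main theorem. Our identity does not need that hypothesis.

**Example: $\mathrm{SO}_7$.** The identity reads
$$L(\Xi,q^{5/2}u)\prod_{j=0}^2(1-q^{2j}u^2)^{A_j}=\frac{Z_{1,\{0\}}(u)\,Z_{2,\{0\}}(u^2)\,Z_{3,\{0\}}(u^3)\,Z_{3,\mathbb Z/3}(u)}{Z_{2,\mathbb Z/2}(-u)\,Z_{3,\{0,1\}}(u^3)},$$
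with $(A_0,A_1,A_2)=\frac N2(1-q^3)\cdot\big((1-q)(1-q^5),\ (1-q)(1+q+q^3),\ 1\big)$.

**Method.** We split $L$ according to the direction of the geodesics (§3). This follows Clozel's compact traces [Cl] and the Newton decomposition of He–Nie and Ciubotaru–He [HN, CH], where pairs like $(K,x)$ appear. Those methods treat one Hecke operator at a time, whereas a finite product formula needs all $p_n$ at once. For this we construct a complex with an endomorphism whose cohomology has only monomial eigenvalues (§4). Moody's induction theorem then yields integer exponents (§5).

## 2. Results used

For $J\subset S$, let $\Phi_J$ and $Q_J$ be the corresponding root system and coroot lattice, and let $E_J=\mathbb RQ_J$. Write $\lambda=\lambda_J+\lambda^J$ with $\lambda_J\in E_J$ and $\lambda^J\perp E_J$. Modules denoted $\pi$ are always finite-dimensional.

**(F1) Bernstein presentation [Lu].** The elements $\theta_\lambda T_w$ with $w\in W_J$ form a basis of a subalgebra $H_J$. It is the affine Hecke algebra of $\tilde W_J=\Lambda\rtimes W_J$, with alcove $C_J\supset C$ and its own basis $\tilde T^J_w$. We have $H_J=\mathcal B\rtimes\Omega_J$, where $\mathcal B$ is the Hecke algebra of $Q_J\rtimes W_J$ and $\Omega_J\cong\Lambda/Q_J$ stabilizes $C_J$. The ring $Z_J=\mathbb C[\Lambda]^{W_J}$ is central in $H_J$.

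For $v\in\mathbb C^\times$ put
$$\Sigma_v=\{z\in\mathbb C^\times: z^a=v^b\text{ for some integers }a\ge1,\ b\}.$$
If $s\in J$ and $t(\alpha_s^\vee)\notin\Sigma_v$, the intertwining element for $s$ gives an isomorphism $\pi_t\cong\pi_{st}$ of generalized weight spaces in any $H_J$-module $\pi$.

**(F2) Pittie–Steinberg [St].** The ring $\mathbb C[\Lambda]$ is finitely generated and projective over each $Z_J$. This applies because $\Lambda$ is the weight lattice of a root system with Weyl group $W$.

**(F3) Scaling [OS, Theorem 1.7], [So, §4].** An irreducible $H_J$-module at $v=v_0>1$ belongs to a continuous family $\pi_v$, $1\le v\le v_0$, of modules on the same space. These are irreducible for $v>1$.

**(F4) Plancherel theorem [Op].** The trace $\tau$ on $H$ given by $\tau(T_w)=\delta_{w,1}$ is an integral of characters of finite-dimensional modules.

**(F5) Moody's theorem [Mo].** If $\Delta$ is finitely generated and virtually abelian, the Grothendieck group of finitely generated $\mathbb C[\Delta]$-modules is generated over $\mathbb Z$ by modules induced from finite subgroups.

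## 3. Splitting by direction

Let $\varpi^J_s\in E_J$, $s\in J$, be the basis dual to the $\alpha_s$, $s\in J$. Langlands' combinatorial lemma [Ar, §8] says that, for all $\lambda\in E$ and $I\subset S$,
$$\sum_{I\subset J\subset S}(-1)^{|J\setminus I|}\,\big[(\lambda,\varpi^J_s)>0\ \ \forall s\in J\setminus I\big]\,\big[\alpha_s(\lambda^J)>0\ \ \forall s\notin J\big]=\delta_{I,S}.$$
Brackets denote indicator functions. Define
$$c_n^{J,\lambda}=\sum_{I\subset J}(-1)^{|J\setminus I|}\,e_I\sum_{\substack{\mu\in W_J\lambda\\ (\mu,\varpi^J_s)>0\ \forall s\in J\setminus I}}\theta_{n\mu}\ \in H_J,$$
$$L_{J,\lambda}(\pi,u)=\exp\sum_{n\geq1}\operatorname{tr}(c_n^{J,\lambda}\mid\pi)\frac{u^n}n.$$
Multiply the lemma by $e_I\theta_{n\lambda}$, and sum over $I$ and $\lambda\in\Xi$. This gives
$$ep_n=\sum_{(J,\lambda)}c_n^{J,\lambda},\qquad L(\Xi,u)=\prod_{(J,\lambda)}L_{J,\lambda}(M,u).\tag{3}$$
Here $J\subset S$, and $\lambda$ runs over representatives of the $W_J$-orbits in $\Xi$, with multiplicity, such that $\alpha_s(\lambda^J)>0$ for all $s\notin J$.

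## 4. A complex and its cohomology

Fix $J$ and $\lambda$. In §§4–5 we work over $R=\mathbb C[\mathbf v^{\pm1},1/g]$, with parameters $\mathbf v^{2n_s}$. The polynomial $g$ is chosen without positive real zeros, so that every finite algebra $H(K)$ attached to a face of $C_J$ is separable over $R$ and contains $e_K$. This is possible because these algebras are semisimple for positive parameters.

Consider the faces $F$ of the Coxeter fan of $W_J$ in $E_J$, taken as relatively open cones and including $\{0\}$. Each has the form $F=wF_I$, where $F_I$ is spanned by the $\varpi_s^J$ with $s\in J\setminus I$. Let $W_F$ be its stabilizer, and put
$$\mathcal K_F=R[\Lambda]\otimes_{R[\Lambda]^{W_F}}e_IH_J.$$
Here $f\in R[\Lambda]^{W_F}$ acts on $e_IH_J$ by left multiplication by $w^{-1}f\in Z_I$. Write $[\mu]$ for the action of $\mu\in\Lambda$ on the first factor. By (F2), $\mathcal K_F$ is finitely generated and projective, both as a right $H_J$-module and as an $R[\Lambda]$-module.

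For $F\subset\overline{F'}$ there is a map $\mathcal K_F\to\mathcal K_{F'}$, $f\otimes h\mapsto f\otimes h$. The group $W_J$ acts compatibly, by $w(f\otimes h)=wf\otimes h\in\mathcal K_{wF}$.

Let $\mathcal F$ be the subfan of those $F$ for which $(\lambda,\cdot)>0$ on $\overline F\setminus\{0\}$. Form the cellular cochain complex
$$\mathcal K^i=\bigoplus_{F\in\mathcal F,\ \dim F=i}\mathcal K_F,$$
with faces oriented by an ordering of $J$. The stabilizer $W_\lambda\subset W_J$ acts on this complex and commutes with $[\lambda]$.

**Lemma 1.** *For every $H_J$-module $\pi$,*
$$\operatorname{tr}(c_n^{J,\lambda}\mid\pi)=\sum_i(-1)^i\operatorname{tr}\big([\lambda]^n\mid(\mathcal K^i)^{W_\lambda}\otimes_{H_J}\pi\big).$$

*Proof.* The $W_\lambda$-orbit of $F=wF_I$ contributes $\mathbb C[\Lambda]^{W_\lambda\cap W_F}\otimes_{\mathbb C[\Lambda]^{W_F}}e_I\pi$. The first factor is projective over $\mathbb C[\Lambda]^{W_F}$, and $[n\lambda]$ has trace $\sum_{\mu\in W_F\lambda}[n\mu]$ on it. So the orbit contributes the trace of $e_I\sum_{\mu\in W_Iw^{-1}\lambda}\theta_{n\mu}$ on $\pi$.

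The rule $wF_I\mapsto W_Iw^{-1}\lambda$ matches the $W_\lambda$-orbits of faces of type $I$ with the $W_I$-orbits in $W_J\lambda$. Under it, $F\in\mathcal F$ becomes the positivity condition in $c_n^{J,\lambda}$. ∎

Specialize $\mathbf v$ to any $v\in\mathbb C^\times$ with $g(v)\ne0$. For $t\in\operatorname{Hom}(\Lambda,\mathbb C^\times)$ put
$$\Phi_t=\{\alpha\in\Phi_J:t(\alpha^\vee)\in\Sigma_v\}.$$
The *$t$-part* of $\mathcal K_F\otimes\pi$ is its generalized $t$-eigenspace for the operators $[\mu]$. The next lemma is a form of Lusztig's reduction theorem [Lu, §8].

**Lemma 2.** *Let $F\subset\overline{F'}$, and suppose that each root of $\Phi_t$ vanishing on $F$ vanishes on $F'$. Then $\mathcal K_F\otimes\pi\to\mathcal K_{F'}\otimes\pi$ is an isomorphism on $t$-parts.*

*Proof.* By equivariance, assume $F=F_I$ and $F'=F_{I'}$. Then $I'\subset I$ and $\Phi_t\cap\Phi_I\subset\Phi_{I'}$. Both sides are exact functors of $\pi|_{H_I}$. We may therefore assume that $\pi$ is an irreducible $H_I$-module. We may also assume that its central character is $W_It$, since otherwise both $t$-parts vanish.

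The group $\mathbb C^\times/\Sigma_v$ is a $\mathbb Q$-vector space. Hence the stabilizer in $W_I$ of $t$ modulo $\Sigma_v$ is generated by the reflections it contains, which are those of $\Phi_t\cap\Phi_I$. So $\operatorname{Stab}_{W_I}(t)\subset W_{I'}$, and $Z_I$ and $Z_{I'}$ have the same completion at $t$.

Let $\pi'=\bigoplus_{t'\in W_{I'}t}\pi_{t'}$, which is an $H_{I'}$-direct summand of $\pi$. The map on $t$-parts is a base change of the projection $e_I\pi\to e_{I'}\pi'$. It remains to show that this projection is bijective.

If $w\in W_I$ is shortest in $wW_{I'}$, its inversions lie outside $\Phi_{I'}$. Applying (F1) along a reduced word gives $\pi_{t'}\cong\pi_{wt'}$ for $t'\in W_{I'}t$. The sets $wW_{I'}t$ are disjoint for distinct cosets, so $\dim\pi=[W_I:W_{I'}]\dim\pi'$. The nonzero map $\pi\to\operatorname{Hom}_{H_{I'}}(H_I,\pi')$ induced by the projection is injective by irreducibility, and hence bijective. Frobenius reciprocity for $H(I')\subset H(I)$ now gives $e_I\pi\cong e_{I'}\pi'$. ∎

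**Lemma 3.** *If $\lambda_J$ is not in the span of $\Phi_t^\vee$, then the $t$-part of $\mathcal K^\bullet\otimes\pi$ is acyclic.*

*Proof.* The hyperplanes of $\Phi_t$ cut $E_J$ into relatively open cones $G$. Filter the complex by $\dim G$. The graded pieces are sums of complexes supported on the faces $F\in\mathcal F$ inside a single $G$.

By Lemma 2, all coefficient maps between faces inside $G$ are isomorphisms. Since $G$ is convex, the coefficient system on $G$ is constant. It suffices to show that the cochain complex of $\{F\in\mathcal F:F\subset G\}$ with coefficients in $\mathbb C$ is acyclic.

By hypothesis there is $\xi\in E_J$, killed by $\Phi_t$, with $(\lambda,\xi)>0$. Note that $G+\mathbb R\xi=G$. Choose a regular $\rho\in E_J$ and put $f(\eta)=\max_{w\in W_J}(\rho,w\eta)$. This function is sublinear, linear on each closed face, and positive away from 0.

Put $\varphi=(\lambda,\cdot)-\varepsilon f$. For small $\varepsilon>0$ we have $\varphi(\xi)>0$, and $F\in\mathcal F$ if and only if $\varphi\ge0$ on $F$. If $F\notin\mathcal F$, then $F\cap\{\varphi\ge0\}$ is empty or homeomorphic to a closed half-space, so its compactly supported cohomology vanishes. Our complex therefore computes $H_c^*(G\cap\{\varphi\ge0\})$.

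For $s\ge0$ we have $\varphi(\eta+s\xi)\ge\varphi(\eta)+s\varphi(\xi)$. Hence $G\cap\{\varphi\ge0\}\cong(G/\mathbb R\xi)\times[0,\infty)$, whose compactly supported cohomology is zero. ∎

**Lemma 4.** *There are $m\ge1$ with $m\lambda_J\in Q_J$, and finitely many integers $b_i$, such that $\prod_i([m\lambda_J]-\mathbf v^{b_i})$ is nilpotent on $H^*(\mathcal K^\bullet)$.*

*Proof.* The cohomology is a finitely generated $R[\Lambda]$-module. Let $(v,t)$ be a point such that $\lambda_J$ is outside the span of $\Phi_t^\vee$. Let $\mathfrak m\subset R[\Lambda]^{W_J}$ be the maximal ideal below it.

The completion of $\mathcal K^\bullet$ at $(v,t)$ is a bounded complex of finite free modules over the $\mathfrak m$-adic completion of $R[\Lambda]^{W_J}$. Its reduction modulo $\mathfrak m$ is the $t$-part of $\mathcal K^\bullet\otimes_{H_J}(H_J/\mathfrak mH_J)$. This is acyclic by Lemma 3. By Nakayama's lemma, $(v,t)$ is outside the support of the cohomology.

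Choose $m_0\geq1$ with $m_0\lambda_J\in Q_J$. We have shown that $t(m_0\lambda_J)\in\Sigma_v$ on the support. So the support is covered by the countably many closed sets $t(m_0\lambda_J)^a=v^b$. As $\mathbb C$ is uncountable, each irreducible component lies in one of them. Take a common multiple of the exponents $a$ and apply the Nullstellensatz. ∎

## 5. Reduction to facets

Let $y\in\Omega_J$ be the image of $\lambda$.

**Proposition 5.** *There is a finite list of data $(K,d,V,\sigma,a,k)$ such that, for all $v>1$ and all $H_J$-modules $\pi$,*
$$L_{J,\lambda}(\pi,u)=\prod\det\big(1-(v^au)^d\,\sigma\otimes y^d\mid V\otimes_{H(K)}\pi\big)^{-k}.\tag{4}$$
*Here $K$ is the type of a face of $C_J$ stable under $y^d$, $(V,\sigma)$ is a coefficient for $(K,y^d)$ depending continuously on $v$, $a\in\mathbb Q$ and $k\in\mathbb Z$. If all components of $\Phi_J$ have type A, we may take $V$ to be the trivial module and $\sigma$ a root of unity.*

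*Proof.* **Step 1: separating the monomials.** The complex $\mathcal K^{W_\lambda}$ is graded by $\Omega_J$. So it equals $P^\bullet\otimes_{\mathcal B}H_J$, where the part $P^\bullet$ of trivial $\Omega_J$-degree consists of finitely generated projective $\mathcal B$-modules. Define $\sigma(c)=[\lambda]\,c\,y^{-1}$ on $P^\bullet$. Then
$$\sigma(cb)=\sigma(c)\,yby^{-1}\qquad(b\in\mathcal B),$$
and $[\lambda]$ acts on $P^\bullet\otimes_{\mathcal B}\pi$ as $\sigma\otimes y$. With $m$ as in Lemma 4, $y^m=\theta_{m\lambda^J}$ is central, and $\sigma^m=[m\lambda_J]$.

Adjoin $\mathbf v^{1/m}$ to $R$. By Lemma 4, $H^*(P^\bullet)$ has a finite $\sigma$-stable filtration such that, on each subquotient, $\sigma=\mathbf v^a\sigma_0$ with $a\in\frac1m\mathbb Z$ and $\sigma_0^m=1$. Each subquotient is a finitely generated right module over the noetherian ring
$$\mathcal A=\mathcal B\rtimes\langle\hat y\mid \hat y^m=1\rangle.$$
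Here $\hat y$ acts on $\mathcal B$ as $y$ does, and on the module as $\sigma_0^{-1}$.

**Step 2: passing to projectives.** The rings $\mathcal B$ and $\mathcal A$ have finite global dimension. We recall the standard argument (compare [OS, §2]). For a right $\mathcal B$-module $U$, form the cellular chain complex $\bigoplus_KU\otimes_{H(K)}\mathcal B$ over the faces of the polytope $\overline{C_J}\cap E_J$, and filter it by length. The graded piece for $w$ is $U$ tensored with the chain complex of the polytope relative to the union of its walls indexed by the left descents of $w$. This is acyclic for $w\ne1$. So the complex resolves $U$. By separability, each term has projective dimension at most one. The bound passes to $\mathcal A$ because $m$ is invertible.

The function
$$(U,\sigma)\mapsto\sum_j(-1)^j\operatorname{tr}\big((\sigma\otimes y)^n\mid\operatorname{Tor}^{\mathcal B}_j(U,\pi)\big)$$
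is thus defined on finitely generated modules and is additive. Apply it to $P^\bullet$, pass to cohomology, and resolve the subquotients of Step 1. By Lemma 1, we obtain finitely many finitely generated projective $\mathcal A$-modules $P$, independent of $v$ and $\pi$, with
$$L_{J,\lambda}(\pi,u)=\prod_P\det\big(1-v^{a_P}u\,\sigma_0\otimes y\mid P\otimes_{\mathcal B}\pi\big)^{\pm1}.\tag{5}$$

**Step 3: the case $v=1$.** Here $\mathcal A$ is the group algebra of $(Q_J\rtimes W_J)\rtimes\mathbb Z/m$. This group acts on $E_J$, and each finite subgroup fixes a point. So each finite subgroup is conjugate into a face stabilizer $W_K\rtimes\langle\hat y^d\rangle$ with $d\mid m$. Put $\mathcal A_{K,d}=H(K)\rtimes\langle\hat y^d\rangle$. By (F5), for each $P$ we have
$$[P]=\sum k_V\,[V\otimes_{\mathcal A_{K,d}}\mathcal A]\quad\text{at }v=1,\qquad k_V\in\mathbb Z.\tag{6}$$
The algebras $\mathcal A_{K,d}$ are semisimple for all $v\ge1$. So each $V$ extends to a continuous family of modules (Tits deformation).

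**Step 4: deformation.** We claim that, at every $v_0>1$, the two sides of (6) give the same value of $\det(1-u\,\sigma_0\otimes y\mid -\otimes_{\mathcal B}\pi)$. The argument follows the treatment of the Euler–Poincaré pairing in [OS].

We may assume $\pi$ irreducible. Take the family $\pi_v$ of (F3). The central element $y^m$ acts on $\pi_v$ by a scalar, also at $v=1$ by continuity. Write this scalar as $\zeta(v)^m$ with $\zeta$ continuous.

For each module $U$ in (6), the spaces $U\otimes_{\mathcal B}\pi_v$ form a vector bundle over $[1,v_0]$. On it, $\zeta(v)^{-1}\sigma_0\otimes y$ has order dividing $m$, so its eigenvalue multiplicities are constant. The claim holds at $v=1$ by (6), and therefore at $v_0$.

Finally, $\sigma_0\otimes y$ cyclically permutes $d$ summands of $(V\otimes_{\mathcal A_{K,d}}\mathcal A)\otimes_{\mathcal B}\pi$, one of which is $V\otimes_{H(K)}\pi$. Substituting in (5) gives (4), where $\sigma$ now denotes the action of $\hat y^{-d}$ on $V$.

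**Step 5: type A.** We refine (6). The group $W_K$ is a product of symmetric groups, permuted by $\hat y^d$. Since $y$ rotates the affine diagrams, a power of $y$ that stabilizes a factor acts trivially on it. By Clifford theory, each irreducible $V$ is induced from a representation $\boxtimes V_i$ of some $W_K\rtimes\langle\hat y^{d'}\rangle$, on which $\hat y^{d'}$ acts as a scalar times the permutation of the tensor factors.

By Young's rule there are exact sequences $0\to V_i^-\to V_i^+\to V_i\to0$, where the $V_i^\pm$ are sums of permutation modules on standard Young subgroups. Choose them compatibly with the permutation. The tensor product of the complexes $V_i^-\to V_i^+$ resolves $\boxtimes V_i$ equivariantly. Its terms are sums of modules induced from characters of groups $W_{K'}\rtimes\langle\hat y^{d''}\rangle$ that are trivial on $W_{K'}$. So only such characters are needed in (6). ∎

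## 6. Proof of Theorem A

The next lemma turns the factors with $J\ne S$ into geodesic zeta functions.

**Lemma 6.** *Let $J\ne S$. Let $y\in\Omega_J$ translate $E_J^\perp$ by a vector $\nu$ with $\alpha_s(\nu)>0$ for all $s\notin J$, and let $y$ stabilize the face of $C_J$ of type $K$. Then there are $z\in\tilde W$ and $h\in H^\times$ such that $(z^{-1}Kz,\,z^{-1}yz)$ is a geodesic type and*
$$h^{-1}\tilde T^J_wh=\tilde T_{z^{-1}wz}\qquad(w\in K\cup\{y\}).$$

*Proof.* Call a wall *transverse* if its root is not in $\Phi_J$. For alcoves, write $\mathfrak a\le\mathfrak a'$ if every transverse wall separating them is crossed in the direction of $\nu$ on the way from $\mathfrak a$ to $\mathfrak a'$. The group $\tilde W_J$ preserves this relation. We use two standard facts.

(a) $\tilde T_g\tilde T_{g'}=\tilde T_{gg'}$ if no wall is crossed both from $C$ to $gC$ and from $gC$ to $gg'C$.

(b) $\tilde T^J_g=\tilde T_g$ if $g\in\tilde W_J$ and $C\le gC$ (compare [BK, §7]).

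To see (b), note that by (a) these $\tilde T_g$ satisfy the braid relations of $\tilde W_J$. After inverting a central translation, they define a homomorphism on its braid group. This agrees with the inclusion $H_J\subset H$ on the generators $\tilde T_s$ ($s\in J$) and $\theta_\mu$ ($\mu$ dominant).

Let $p$ be the barycentre of the type $K$ face of $\overline{C_J}\cap E_J$, shifted along $\nu$ so that it lies on no transverse wall. Then $wy^jp=p+j\nu$ for $w\in W_K$. Let $zC$ be the unique alcove in $C_J$ whose closure contains $p$.

The elements of $K$ are reflections in walls of $zC$. The walls separating $zC$ from $y^jzC$ are exactly the transverse walls meeting $[p,p+j\nu]$. Hence $(z^{-1}Kz,z^{-1}yz)$ is a geodesic type. Also $zC\le wzC$ for $w\in K\cup\{1,y\}$.

Let $\varkappa\in\tilde W_J$ be the translation by a multiple of $\nu$ so large that $C\le\varkappa zC$ and $C\le\varkappa wC$ for these $w$. It is central in $\tilde W_J$. For $g=\varkappa w$ we have two chains,
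$$C\le gC\le g\varkappa zC\qquad\text{and}\qquad C\le\varkappa zC\le g\varkappa zC.$$
The second step of the first chain and the first step of the second cross only transverse walls. By (a),
$$\tilde T_g\tilde T_{\varkappa z}=\tilde T_{g\varkappa z}=\tilde T_{\varkappa z}\tilde T_{z^{-1}gz}.$$
Moreover $\tilde T_g=\tilde T_w^J\tilde T_\varkappa$ by (b), and $\tilde T_{z^{-1}gz}=\tilde T_{z^{-1}wz}\tilde T_{z^{-1}\varkappa z}$ by (a). Cancelling the case $w=1$ proves the lemma with $h=\tilde T_{\varkappa z}$. ∎

For each $(J,\lambda)$ in (3) with $J\ne S$, apply Lemma 6 to $y^d$, with $\nu=d\lambda^J$. By (1), each factor of (4) becomes
$$Z\big(z^{-1}Kz,\,x,\,V;\ v^{ad}q_x^{-1/2}u^d\big)^k,\qquad x=z^{-1}y^dz.$$
These form the second product in Theorem A. If $\Phi$ has type A or rank at most two, every proper $\Phi_J$ has only components of type A. The coefficients can then be taken trivial, with the scalar $\sigma$ absorbed in the monomial.

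Let $L_0(u)$ be the product of the factors of (3) with $J=S$. Since $\Omega$ is finite, the operators $\sigma\otimes y^d$ in (4) have finite order. So $L_0$ is a product of integer powers of $1-\beta_iu$, for a fixed finite list of monomials $\beta_i$. The next lemma shows that the exponents are proportional to $N$, which completes the proof of Theorem A.

**Lemma 7.** *Put $\langle f\rangle=\tau(ef)/\tau(e)$. Then $L_0(u)=\exp\big(N\sum_{n\ge1}\langle p_n\rangle u^n/n\big)$.*

*Proof.* As $H(K)$ is semisimple, a separability idempotent projects $V\otimes_{\mathbb C}\pi$ onto $V\otimes_{H(K)}\pi$. Hence the trace of $(\sigma\otimes y^d)^j$ on the latter equals $\operatorname{tr}(h_jy^{dj}\mid\pi)$, for some $h_j\in H(K)$ independent of $\pi$.

By (3), (4) and Lemma 6, $ep_n$ has the same trace on every $\pi$ as an element $g_n+g_n'$ of the following form.

- $g_n$ accounts for $J=S$. It is a combination of elements $T_w$, where $w$ stabilizes a face of $C$.
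- $g_n'$ is a combination of elements $T_{wx^j}$, where $(K,x)$ is a geodesic type, $w\in W_K$ and $j\ge1$.

We have $\tau(g_n')=0$, so (F4) gives $\tau(g_n)=\tau(ep_n)$.

Suppose $w$ stabilizes a face of $C$ and $\delta(c,\gamma c)=w$. Then $\gamma$ stabilizes a facet of $X$, so $\gamma=1$ and $w=1$. Therefore $\operatorname{tr}(g_n\mid M)=|\Gamma\backslash\mathcal C|\,\tau(g_n)$. Likewise $N=|\Gamma\backslash\mathcal C|\,\tau(e)$. The lemma follows. ∎

## 7. Proof of Theorem B

### 7.1 The geodesic factors

Let $\lambda=\pm\epsilon_i$ and $J\ne S$. The vector $\lambda^J$ is either zero or, up to sign, the average of the basis vectors in one general linear block of $J$. The positivity condition in (3) therefore leaves exactly the pairs $(J,\epsilon_1)$ with $J=S\setminus\{s_k\}$, $1\le k\le r$.

For such $J$, the algebra $H_J$ is the tensor product of the affine Hecke algebras of $\mathrm{GL}_k$ and $C_{r-k}$. Moreover
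$$c_n^{J,\epsilon_1}=c_n\otimes e_{\{s_{k+1},\dots,s_r\}},$$
where $c_n$ is the corresponding element for $\mathrm{GL}_k$.

The vertices of the reduced alcove of $\mathrm{GL}_k$ are indexed by $\mathbb Z/k$, and $\omega=\omega_k$ rotates them. Let $e_D$ be the idempotent of the face with vertex set $D$. Let $\omega$ act diagonally on
$$\mathcal L^j(\pi)=\bigoplus_{|D|=j+1}e_D\pi\otimes\det(\mathbb C^D).$$
The next lemma is a Hecke algebra form of Drinfeld's comparison with Euler–Poincaré functions [La, Ch. 5]. The orientation signs are modelled on [KY].

**Lemma 8.** *For every module $\pi$ over the affine Hecke algebra of $\mathrm{GL}_k$,*
$$\operatorname{tr}(c_n\mid\pi)=q^{-n(k-1)/2}\sum_j(-1)^j\operatorname{tr}(\omega^n\mid\mathcal L^j(\pi)).$$

*Proof.* By the Zelevinsky classification [Ze, Ro], the Grothendieck group is spanned by the modules induced from characters of parabolic subalgebras $H_I$ on which $T_s\mapsto q$ for $s\in I$. Such a character is determined by the scalars $\zeta_1,\dots,\zeta_l$ through which the rotations of its $l$ blocks act.

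Suppose $l=1$. All idempotents act as 1. In $c_n$, only the $\mu$ with $(\mu,\varpi_s)\le0$ for every $s$ survive, so only $\mu=\epsilon_k$ survives. The element $\theta_{\epsilon_k}$ acts by $q^{-(k-1)/2}\zeta_1$. The alternating sum on the right is $\zeta_1^n$ times the Lefschetz number of a self-map of a simplex, which is 1. So the two sides agree.

Suppose $l>1$. We show that both sides vanish. By continuity, assume $\zeta_i/\zeta_j\notin\Sigma_v$ for $i\ne j$. Every $\Phi_t$ that occurs is then conjugate to $\Phi_I$. The vector $\epsilon_1-\frac1k(\epsilon_1+\dots+\epsilon_k)$ has nonzero sum on every proper block, so it is outside the span of $\Phi_t^\vee$. The left side vanishes by Lemmas 1 and 3.

For the right side, let $q$ decrease to 1 with the $\zeta_i$ fixed. Since $\omega^k$ acts by a constant scalar, the traces of $\omega^n$ on $\mathcal L^j(\pi)$ do not change. At $q=1$, $\mathcal L^\bullet(\pi)$ is the equivariant cochain complex of the affine Coxeter complex. It computes $H^*(Q'\rtimes S_k,\pi)=H^*(Q',\pi)^{S_k}$, where $Q'$ is the coroot lattice of $\mathrm{GL}_k$. This vanishes because no weight of $\pi$ is trivial on $Q'$. ∎

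Apply Lemma 8 to $\pi=e_{\{s_{k+1},\dots,s_r\}}M$, and group the sets $D$ into translation classes. This gives
$$L_{J,\epsilon_1}(M,z)=\prod_D\det\big(1-\varepsilon(D)(q^{-(k-1)/2}z)^d\,\omega^d\mid e_D\pi\big)^{(-1)^{|D|}}.$$
The corresponding closed face of $C_J$ is $\Pi_{k,D}$. Lemma 6 conjugates $\omega^d$ to $q_x^{-1/2}T_x$ for a geodesic type $(K,x)$.

A bi-infinite path of this type is the image, under an apartment chart, of the facets containing the points $\omega^{dj}p$, $j\in\mathbb Z$. The intersection of the half-apartments containing these points is $\Pi_{k,D}$. So two charts give the same path exactly when they agree on $\Pi_{k,D}$. Hence the zeta function of $(K,x)$ with trivial coefficient is $Z_{k,D}$.

Counting the walls crossed by the translation $\omega^k$ gives $q_x=(q_0q_rq^{2r-k-1})^d$. With $z=\sqrt{q_0q_r}\,q^{r-1}u$, we get
$$(q^{-(k-1)/2}z)^dq_x^{-1/2}=u^d.$$
This produces the right side of Theorem B.

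### 7.2 The elementary factor

By Lemma 7, it remains to compute $\langle p_n\rangle$. Put
$$\eta=q^{-1},\qquad a=(q_0q_r)^{-1/2},\qquad b=-(q_0/q_r)^{1/2},\qquad (c)_k=\prod_{i=0}^{k-1}(1-c\eta^i).$$
Each $\langle p_n\rangle$ is a rational function of the $q_s^{1/2}$, so we may assume $q_r>q_0>1$. By Macdonald's Plancherel formula [Ma, Op], $\langle\cdot\rangle$ is then the average over $|x_1|=\dots=|x_r|=1$ with density proportional to
$$\prod_i\frac{|1-x_i^2|^2}{|(1-ax_i)(1-bx_i)|^2}\prod_{i<j}\frac{|(1-x_ix_j)(1-x_i/x_j)|^2}{|(1-\eta x_ix_j)(1-\eta x_i/x_j)|^2},$$
and $p_n=\sum_i(x_i^n+x_i^{-n})$.

Write $\hat x=x+x^{-1}$ and take $0<z<1$. Mimachi's dual Cauchy identity [Mi, Theorem 2.1], with one dual variable $y$, states that
$$\prod_{i=1}^r(\hat y-\hat x_i)=\sum_{j=0}^r(-1)^jK_{(1^j)}(x;\mathsf q,\eta;a,b,z,0)\,P_{r-j}(y).$$
Here $K_{(1^j)}$ is a monic Koornwinder polynomial. The $P_n$ are the monic Askey–Wilson polynomials with base $\eta$ and parameters $(a,b,z,0)$.

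Average against the Koornwinder density. By orthogonality only $j=0$ remains. As $\mathsf q\to0$, that density tends to ours divided by $\prod_i(\hat z-\hat x_i)$, up to a constant. Normalizing at $y=z$ and using the hypergeometric series for $P_r$, we obtain
$$\Big\langle\prod_i\frac{\hat y-\hat x_i}{\hat z-\hat x_i}\Big\rangle=\frac{P_r(y)}{P_r(z)}=\sum_{k=0}^r\frac{(\eta^{-r})_k(zy)_k(z/y)_k}{(az)_k(bz)_k(\eta)_k}\,\eta^k.$$
Differentiate in $\hat y$ at $y=z$, using $(1-zy)(1-z/y)=z(\hat z-\hat y)$. Then multiply by $z^{-1}-z$. Since $(z^{-1}-z)/(\hat z-\hat x)=1+\sum_{n\ge1}(x^n+x^{-n})z^n$, the result is
$$r+\sum_{n\ge1}\langle p_n\rangle z^n=-\sum_{k=1}^r\frac{(\eta^{-r})_k\,(z^2)_k\,\eta^k}{(1-\eta^k)(az)_k(bz)_k}.$$

Substitute $z=\sqrt{q_0q_r}\,q^{r-1}u$ and multiply by $N$. The right side becomes the left side of (2). It is bounded at infinity and has only simple poles, so it has an expansion of the stated form. Comparing coefficients gives
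$$N\langle p_n\rangle z^n=\sum_j\big(A_jq^{jn}+B_j(-q_0q^j)^n\big)u^n\qquad(n\ge1).$$
By Lemma 7,
$$L_0(z)=\prod_j(1-q^ju)^{-A_j}(1+q_0q^ju)^{-B_j}.$$
The exponents are integers because $L_0$ is a rational function. Together with (3) and §7.1, this proves Theorem B. ∎
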